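\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\sH}{\mathsf{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the widths of resonances of arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that outside any finite union of polygons, and on any flat surface with cone points and Euclidean ends, the large resonances satisfy
$$|\Im\lambda|\geq \exp\big(-(\Re\lambda)^{a}\big)\quad\text{for some } a<1,$$
and that the cutoff resolvent obeys the corresponding bound. Nothing is assumed about the angles or the trapped set. For smooth obstacles the exponent $a=1$ cannot be lowered. The proof also gives a power saving in the Donnelly--Fefferman bounds for eigenfunctions of every polygon.
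\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected, oriented flat surface with finitely many cone points and with Euclidean ends, and let $\Delta\geq0$ be the Friedrichs extension of its Laplacian. The cone angles are arbitrary, any number of cone points may be collinear, and the geodesic flow may be trapping. Let $R(\lambda)$ be the meromorphic continuation of $(\Delta-\lambda^2)^{-1}$ from the upper half-plane. Its poles are the resonances. We ask how close they can come to the real axis.

\begin{theorem}\label{thm:res}
Let $\chi$ be bounded and compactly supported. There exist $a<1$ and $k_0$ such that the region
$$\Re\lambda\geq k_0,\qquad |\Im\lambda|\leq\exp\big(-(\Re\lambda)^a\big)$$
contains no resonances, and in this region
$$\|\chi R(\lambda)\chi\|_{L^2\to L^2}\leq\exp\big((\Re\lambda)^a\big).$$
\end{theorem}

The same statement follows for the Dirichlet or Neumann problem outside any finite union of disjoint polygons with connected complement. The double of such a domain is a surface of the above kind, and the two boundary conditions correspond to odd and even functions on it.

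Theorem~\ref{thm:res} comes from a unique continuation estimate on closed surfaces.

\begin{theorem}\label{thm:uc}
Let $X$ be a closed, connected, oriented flat surface with cone points. There exist $c\in(0,1)$ and $k_0$ such that for $k\geq k_0$, for every ball $U\subset X$ of radius $k^{-c}$ and for every $u$ in the domain of $\Delta$,
$$\|u\|_{L^2(X)}\leq \exp(k^{1-c})\big(\|u\|_{L^2(U)}+\|(\Delta-k^2)u\|_{L^2(X)}\big).$$
\end{theorem}

\begin{coro}\label{cor}
For every bounded polygon $\Omega$ there is $c\in(0,1)$ with the following properties.
\begin{enumerate}
\item A normalized Dirichlet or Neumann eigenfunction with large eigenvalue $k^2$ has norm at least $\exp(-k^{1-c})$ on $\Omega\cap B(x,k^{-c})$, for every $x\in\Omega$. Its order of vanishing is at most $16k^{1-c}$ at every point farther than $8k^{-c}$ from the vertices.
\item If $b\geq0$ is continuous on $\overline\Omega$ and $b\not\equiv0$, then solutions of the Dirichlet problem for $\pa_t^2+\Delta+b\pa_t$ with data in the domain of the generator decay in the energy norm like $(\log t)^{-1/(1-c)}$.
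\end{enumerate}
\end{coro}

For nontrapping polygons and conic manifolds, under further conditions on the cone points, Baskin--Wunsch \cite{BW} found a logarithmic region free of resonances. Galkowski \cite{Ga} determined its size, and Hillairet--Wunsch \cite{HW} described the string of resonances on its boundary. Much less is known once geodesics are trapped. Chandler-Wilde--Spence--Gibbs--Smyshlyaev \cite{CSGS} proved a polynomial bound for a class of obstacles admitting a Morawetz multiplier, such as two parallel squares. Lafontaine--Spence--Wunsch \cite{LSW} proved a polynomial bound under arbitrary trapping, but only outside a small set of frequencies.

The general bound valid at all frequencies is the $e^{Ck}$ of Burq \cite{Bu}, for smooth obstacles. It is attained by an elliptical cavity \cite{BCGLL}, and for general compact obstacles the growth can be arbitrarily fast (see \cite{CS}). The counterparts of Burq's bound for Corollary~\ref{cor} are the mass $e^{-Ck}$ and vanishing order $Ck$ of Donnelly--Fefferman \cite{DF}, and the decay rate $1/\log t$ of Lebeau \cite{Le} and Burq \cite{Bu}. All three are sharp on the disc. On polygons, lower bounds for the mass of eigenfunctions were known on neighborhoods of the full set of vertices \cite{HHM,CGM}, and for a density one subsequence when the angles are rational \cite{MR}. Our results show that every polygon improves on the smooth bounds by a power in the exponent.

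In \cite{HW} diffraction creates a weak trapping where the geodesic flow has none. Here it limits the trapping that the flow does have. Consider a quasimode whose error, and whose mass on a small ball, are $\exp(-k^{1-o(1)})$. Suppose that a ray from the ball grazes a cone point and goes on to reach the ball again. Comparing the incoming and outgoing waves, we find that the quasimode does not diffract at that cone point: near it, the quasimode is $2\pi$-periodic in the polar angle. Rays may then be continued through the cone point on any sheet, and we use this freedom to reach a second cone point, and eventually all of them. A wave that diffracts nowhere can be followed along broken geodesics. These lead to the ball unless they close up quickly, and along a closed one the wave reduces to a single separated mode. Neighboring modes must agree, which carries the wave to the ball after all.

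The geometric input is an inequality for angular Fourier modes on the unit tangent bundle. It rests on an identity of Guillemin--Kazhdan \cite{GK}, which was applied to flat cone surfaces by Forni--Moll \cite{FM} and to the ergodicity of triangular billiards in \cite{OA}. We took the idea of using it from these works, and we prove the form that we need in the appendix.

Our proof is by contradiction and gives no value for $a$. We expect that the resolvent of every polygon is in fact polynomially bounded, but we have not proved this.

\section{Conic geometry}\label{sec:geom}

Until \S\ref{sec:other}, $X$ is closed. Let $\Sigma$ be the set of cone points (we mark a point if there are none), and let $X^\circ=X\setminus\Sigma$. Fix $r_0<1$ such that the balls $B(v,10r_0)$, $v\in\Sigma$, are disjoint and are exact cones. For large $k$, let $X_k$ be the complement of the balls $B(v,k^{-5})$.

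A \emph{frame} is a unit tangent vector over $X^\circ$. We write $|E|$ for the Liouville measure of a set of frames. Let $\gamma(\tau)$ be a path in $X^\circ$ starting at the base point of a frame $p$. Then $p$ can be parallel transported along $\gamma$, and $\gamma$ has a \emph{development} $z(\tau)=(x(\tau),y(\tau))$ in $\RR^2$, with $p$ placed at the origin and pointing along $e_1$. If $\gamma$ is closed, its \emph{holonomy} is the rigid motion that takes the development of one turn to that of the next. While $\gamma$ remains in $B(v,10r_0)$, the point $v$ has a well-defined developed position. For all paths used below, the length and the total variation of the polar angle near cone points are bounded by a fixed power of $k$.

Let $\sH_1$ and $\sH_2$ be the vector fields that transport a frame forward and sideways. Let $B$ be a ball of radius $r_B\in[k^{-1},1]$, at distance at least $r_B$ from $\Sigma$. Let $F$ be a measurable function on the frames over $X_k$, with $0\leq F\leq 1$, which vanishes over $B$ and is $N$-Lipschitz under parallel transport. In the appendix we show that
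\begin{equation}\label{pestov}
\Big(\int F\Big)^2\leq Cr_B^{-2}\big(\|\sH_1F\|_{L^2}\|\sH_2F\|_{L^2}+k^{-5}N\big).
\end{equation}
Since the right side involves the product of the two derivatives, sideways motion can be traded for forward motion.

\begin{prop}\label{prop:connect}
There is $C_0\geq1$ such that the following holds. Let $k^{-1}\leq w\leq1\leq t\leq k$, and let $E$ be an open set of frames with $|E|\geq C_0/(r_B^2tw)$. Then some frame of $E$ is joined to $B$ by a path in $X_k$ with $\int|dx|\leq t$ and $\int|dy|\leq w$.
\end{prop}

\begin{proof}
Discarding a set of measure $O(k^{-10})$, we may assume that $E$ lies over $X_k$. Let $d(q)$ be the infimum of $\int(|dx|/t+|dy|/w)$ over paths in $X_k$ that transport a frame of $E$ to $q$. This function is upper semicontinuous. Suppose that $d\geq1$ over $B$.

Let $m_i=|\{d<1-2^{-i}\}|$ for $i\geq1$. Apply \eqref{pestov} to the function that equals $1$ for $d\leq1-2^{-i}$, equals $0$ for $d\geq1-2^{-i-1}$, and is affine in $d$ in between. This gives
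$$m_i^2\leq C4^ir_B^{-2}\Big(\frac{m_{i+1}}{tw}+\frac{k^{-5}}{w}\Big)\leq4^iA\,m_{i+1},\qquad A=\frac{C'}{r_B^2tw},$$
because $m_{i+1}\geq1/2k$. The $m_i$ are bounded, so iteration yields
$$|E|\leq m_1\leq\prod_{i\geq1}(4^iA)^{2^{-i}}=16A.$$
This is false if $C_0$ is large.
\end{proof}

We also need Poincar\'e recurrence in a quantitative form. Let $p$ be a frame at the center of a Euclidean disc of radius $2w$, and let $\delta$ be small. The \emph{section} $\mathcal C(p,w,\delta)$ consists of the frames obtained by moving $p$ sideways by less than $w$ and rotating it by less than $\delta$.

\begin{lemma}\label{lem:return}
Let $\mathcal C=\mathcal C(p,w,\delta)$.
\begin{enumerate}
\item If the geodesics from $\mathcal C$ stay until time $L$ in a set of measure less than $w\delta L$, then one of them returns to $\mathcal C$ by that time.
\item Some geodesic from $\mathcal C$ to $\mathcal C$ has length at most $C/(w\delta)$ and stays at distance at least $w\delta/C$ from $\Sigma$.
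\end{enumerate}
\end{lemma}

\begin{proof}
The Liouville flux through $\mathcal C$ is at least $2w\delta$, and the trajectories are disjoint until their first return. This proves (1). It also shows that those not returning by time $L$ carry flux $O(1/L)$, and that those coming within $\mu$ of $\Sigma$ before they return carry flux $O(\mu)$. This proves (2).
\end{proof}

\section{Analytic preliminaries}

From now on we work along a sequence $k\to\infty$. A positive quantity $m$ is \emph{mild} if $|\log m|=o(\log k)$, so it may be either large or small. A quantity is \emph{negligible} if it is $O(e^{-mk})$ for some mild $m$. A negligible quantity stays negligible when it is multiplied by $k^C$ or raised to a mild power. Such bounds are understood to be uniform in the points, frames and paths concerned.

Suppose that Theorem~\ref{thm:uc} is false. Taking $c=1/j$ and letting $j\to\infty$, we obtain functions $u$ and balls $B$ of mild radius $r_B$ such that
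\begin{equation}\label{standing}
\|u\|=1,\qquad \|(\Delta-k^2)u\|\ \text{ and }\ \|u\|_{L^2(2B)}\ \text{ are negligible}.
\end{equation}
Here $2B$ is the concentric ball of twice the radius. Passing to a smaller ball, we may assume that $2B$ is at distance at least $r_B$ from $\Sigma$. We will derive a contradiction from \eqref{standing}.

We may also assume that $(\Delta-k^2)u=0$ in each $B(v,4r_0)$. To see this, use Weyl's bound and scaling to find a radius in $[5r_0,6r_0]$ for which $k^2$ is at distance at least $1/C$ from the Dirichlet spectrum of the ball about $v$. Solve away the error in that ball, cut off the solution, and subtract it from $u$. The change is negligible.

In polar coordinates at a cone point of angle $\beta$ we then have
$$u=\sum_{\nu\in(2\pi/\beta)\ZZ}c_\nu J_{|\nu|}(kr)e^{i\nu\varphi},\qquad r<4r_0.$$
For $1\leq T\leq r_0k$,
\begin{align}
|c_\nu|&\leq Ck^{1/2}\|u\|_{L^2(2r_0<r<3r_0)} &&\text{if } |\nu|\leq r_0k,\label{low}\\
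|c_\nu J_{|\nu|}(kr)|&\leq Ck\,(4kr/T)^{|\nu|/2} &&\text{if } |\nu|\geq T,\ r\leq T/4k.\label{high}
\end{align}
The first bound follows from Debye's asymptotics \cite[Ch.~10]{Ol}. For the second, the Riccati equation for $xJ_\nu'/J_\nu$ shows that $x^{-\nu/2}J_\nu(x)$ increases on $(0,\nu/2]$, and we compare with the norm of $u$ on $T/4k<r<T/2k$. Taking $T=r_0k$, we see that the modes $|\nu|>r_0k$ are negligible for $r\leq r_0/16$. It follows that
\begin{equation}\label{somewhere}
|u(x_0)|\geq k^{-C}\quad\text{for some $x_0$ at distance at least $r_0/16$ from $\Sigma$.}
\end{equation}

The factor $\sin\pi\nu$ governs the diffracted wave on a cone \cite{CT}, which suggests the following definition.

\begin{defi}
A cone point is \emph{transparent} if there is $T\leq r_0k$, with $T/k$ mild, such that $c_\nu\sin\pi\nu$ is negligible for $|\nu|\leq T$.
\end{defi}

Let $S\subset\Sigma$ be a set, possibly empty, of points known to be transparent, and call the other cone points \emph{opaque}. Choose a mild $\eta\to0$ with $100\eta\leq r_B$, and with $160k\eta\leq T$ for each point of $S$. At such a point let $D=u(r,\varphi+2\pi)-u(r,\varphi)$ and $\nu_0=\min(1,2\pi/\beta)$. By \eqref{high} and the bound $|J_\nu(x)|\leq2x^{\nu_0}$ for $\nu\geq\nu_0$,
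\begin{equation}\label{jump}
|D|+|\pa_\varphi D|\leq\varepsilon r^{\nu_0}\quad\text{for } r\leq10\eta,
\end{equation}
with $\varepsilon$ negligible.

Along a developed path $\gamma$, define functions on discs in the plane by
$$u_\tau(z)=u\big(\exp_{\gamma(\tau)}(z-z(\tau))\big),\qquad|z-z(\tau)|<\eta.$$
We write $u_p$ for the one at the initial frame $p$. These functions are bounded in $L^2$. If the disc contains the developed position of a cone point, then $u_\tau$ may jump across the radial segment behind it.

\begin{lemma}\label{lem:local}
Consider a piece of $\gamma$, from $\tau$ to $\tau'$, that stays within $4\eta$ of $\gamma(\tau)$. If no opaque point is within $\eta$ of this piece, then:
\begin{enumerate}
\item $|\int u_\tau(\Delta-k^2)\psi|\leq\varepsilon\|\psi\|_{C^1}$ for test functions $\psi$ on the disc, with $\varepsilon$ negligible;
\item $u_\tau-u_{\tau'}$ is negligible where both are defined.
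\end{enumerate}
If there is such an opaque point, (1) and (2) hold on any open half-plane that contains the developed piece and omits that point.
\end{lemma}

\begin{proof}
Away from cone points, (1) follows from \eqref{standing} and the two functions in (2) coincide. Near a transparent point, apply Green's formula on the slit disc. The jumps of $u_\tau$ and of its normal derivative are $D$ and $r^{-1}\pa_\varphi D$, whose integrals are negligible by \eqref{jump}. The tip contributes nothing, since $u$ is bounded and $\pa_ru=O(r^{\nu_0-1})$. In (2), the two functions are values of $u$ at polar angles differing by $2\pi n$ with $|n|\leq k^C$, so \eqref{jump} applies again. In the opaque case, both functions are restrictions of a single solution developed on the half-plane.
\end{proof}

\section{Beams through a cone point}

We test $u$ against the complex source beams of Deschamps \cite{De},
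$$g_\pm(z)=\int_{-\pi}^{\pi}e^{k(\cos s-1)\pm ik(x\cos s+y\sin s)}\,ds=2\pi e^{-k}I_0\Big(k\sqrt{(1\pm ix)^2-y^2}\Big).$$
They solve the Helmholtz equation in the plane. If the square root is $A+iA'$, then $(1-A^2)(1+A'^2)=y^2$ and $|A'|\leq|z|$. Hence
\begin{equation}\label{beam}
|g_\pm(z)|\leq2\pi\exp\Big(-\frac{ky^2}{2(1+|z|^2)}\Big).
\end{equation}
By interior estimates, derivatives cost only powers of $k$.

\begin{defi}\label{def:dark}
Let $\theta$ be a direction at a cone point $v$. Develop a neighborhood of the ray $\varphi=\theta$ so that $v$ is the origin and the ray is the positive $x$-axis. We call $\theta$ \emph{dark} if there is a path to $B$, starting within $\eta/10$ of $(3\eta,0)$, with the following properties for some mild $\mu\leq\eta/10$.
\begin{enumerate}
\item Along the path, $|x(\tau)|\leq1/\mu$ and $|y(\tau)|\leq\eta/10$.
\item Whenever an opaque point is within $2\eta$ of $\gamma(\tau)$, its developed ordinate $y_*$ satisfies $|y_*|\geq\mu$ and $y(\tau)/y_*<1$.
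\end{enumerate}
An interval of directions is dark if this holds with a common $\mu$.
\end{defi}

Condition (2) says that the path and the axis pass each opaque point on the same side.

\begin{lemma}\label{lem:dark}
Let $d_\nu=c_\nu e^{-k}I_{|\nu|}(k)$. If $\theta$ is dark, then both of the sums
$$F_\pm(\theta)=\sum_{|\nu|\leq r_0k}d_\nu\,e^{\pm i\pi|\nu|/2}e^{i\nu\theta}$$
are negligible.
\end{lemma}

\begin{proof}
Take $\theta=0$ and write $g=g_\pm$. Let $\chi(y)$ be supported in $|y|<\mu$ and equal to $1$ for $|y|<\mu/2$. Let $\psi(x)$ increase from $0$ to $1$ on $|x|<\eta/10$, and put $\psi_\tau=\psi(x-x(\tau))$. Define
$$\Phi(\tau)=\int u_\tau\,\chi\,[\pa_x^2,\psi_\tau]g\;dz.$$
Divide the path into pieces of length at most $\eta/10$. On each piece, apply Lemma~\ref{lem:local} with the test function $\chi(\psi_\tau-\psi_{\tau'})g$, using the half-plane $y/y_*<1$ near an opaque point. The terms in which $\chi$ is differentiated are negligible by \eqref{beam}. Thus $\Phi(\tau)-\Phi(\tau')$ is negligible. At the end of the path $\Phi$ is negligible by \eqref{standing}, so it is also negligible at the start.

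At the start, $\Phi$ is an average in $x$ of the flux $\int\chi\,(u\pa_xg-g\pa_xu)\,dy$. By Green's formula and \eqref{beam}, we may measure this flux on an arc of the circle $r=3\eta$ instead, and we may drop the modes $|\nu|>r_0k$. Therefore $\sum_{|\nu|\leq r_0k}c_\nu\Phi_\nu(3\eta)$ is negligible, where
$$\Phi_\nu(r)=\int\chi_1(\varphi)\,(e_\nu\pa_rg-g\pa_re_\nu)\,r\,d\varphi,\qquad e_\nu=J_{|\nu|}(kr)e^{i\nu\varphi}.$$
Here $\chi_1$ is supported in $|\varphi|<1$ and equals $1$ for $|\varphi|<1/2$.

The function $\Phi_\nu$ is defined for all $r>0$, and
$$\Phi_\nu'(r)=-\frac1r\int g\,(\chi_1''+2i\nu\chi_1')\,e_\nu\,d\varphi.$$
By \eqref{beam} and the uniform bound $|J_{|\nu|}(x)|\leq x^{-1/3}$ \cite{La}, this derivative has negligible integral over $r\geq3\eta$. Stationary phase as $r\to\infty$, with $k$ fixed, gives
$$\Phi_\nu(\infty)=\pm2i\,e^{\pm i\pi|\nu|/2}\int\chi_1(\varphi)\,e^{k(\cos\varphi-1)+i\nu\varphi}\,d\varphi+O(e^{-k}).$$
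By Schl\"afli's formula, the integral is $2\pi e^{-k}I_{|\nu|}(k)+O(e^{-k/10})$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $\Theta$ be an interval of directions at $v$, of mild length. If $\Theta$ and $\Theta+\pi$ are dark, then $v$ is transparent.
\end{prop}

\begin{proof}
The terms with $\nu\leq0$ cancel in
$$F_+(\theta+\pi)-F_-(\theta)=2i\sum_{0<\nu\leq r_0k}d_\nu\,e^{i\pi\nu/2}\sin(\pi\nu)\,e^{i\nu\theta}.$$
This is a polynomial in $\zeta=e^{2\pi i\theta/\beta}$. It is $O(k^C)$ on the unit disc by \eqref{low}, and it is negligible on an arc of mild length. By the two-constants theorem it is $O(e^{-mk})$ on $|\zeta|=1/2$, with $m$ mild. Cauchy's inequalities give $|d_\nu\sin\pi\nu|\leq Ce^{C\nu-mk}$.

Debye's asymptotics give $e^{-k}I_\nu(k)\geq C^{-1}k^{-1/2}e^{-\nu}$ for $0\leq\nu\leq k$. Hence $c_\nu\sin\pi\nu$ is negligible for $0<\nu\leq mk/C'$. For negative $\nu$, use $F_-(\theta+\pi)-F_+(\theta)$ in the same way.
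\end{proof}

\section{Absence of diffraction}

A given cone point need not be visible from $B$ along any ray of mild length. We will find one opaque point that can be reached through the transparent ones, and then repeat.

\begin{prop}\label{prop:all}
Along a subsequence, every cone point is transparent.
\end{prop}

\begin{proof}
Suppose that $S\neq\Sigma$. We show that Proposition~\ref{prop:criterion} applies at some opaque point. Along a subsequence this point is independent of $k$, so we can add it to $S$ and decrease $\eta$. After finitely many steps, $S=\Sigma$.

\emph{A path to an opaque point.} Apply Proposition~\ref{prop:connect}, with $w=\eta^3$ and $t$ mild and large, to the frames within $\eta^3$ of an opaque point. Reversing the path, we get a path $\gamma$ of length at most $t+1$ that starts in $B$, develops in $|y|\leq\eta^3$, and ends within $\eta^3$ of that point.

A \emph{visit} is a maximal subarc of $\gamma$ in a ball $B(v,4\eta)$, with $v$ opaque, that comes within $2\eta$ of $v$. The number $n$ of visits is mild. Let $y_1,\dots,y_n$ be the developed ordinates of the points visited, and put $\mu_0=\eta^2/4n$. As $i$ goes from $0$ to $n$, the quantity $\min(\eta^2,|y_1|,\dots,|y_i|)$ falls from $\eta^2$ to at most $2\eta^3$. Let $i$ be the first step at which it falls by at least $\mu_0$, and let $d$ be its value before that step. Then
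$$\tfrac34\eta^2\leq d\leq\eta^2,\qquad|y_i|\leq d-\mu_0,\qquad|y_j|\geq d\ \text{ for } j<i.$$
Stop $\gamma$ at the start of the $i$-th visit, and join it vertically to the $x$-axis. Call the result $\gamma_0$. At its end, let $q$ be the horizontal frame that points toward the cone point.

\emph{A path from $B$ to $B$.} Choose a mild $\zeta$ with $100\zeta(t+2)\leq\min(\mu_0,\eta^3)$. Lemma~\ref{lem:return}(2) gives a geodesic $\gamma_1$ from $\mathcal C(q,\zeta,\zeta)$ to itself, of mild length $t_1$, at distance at least $\mu_1$ from $\Sigma$, where $\mu_1\leq\mu_0$ is mild. Let $\Gamma$ consist of $\gamma_0$, then $\gamma_1$, then $\gamma_0$ reversed, joined by segments along the section.

Develop $\Gamma$ so that $\gamma_1$ is the interval $[0,t_1]$ of the $x$-axis. By the choice of $\zeta$, the whole of $\Gamma$ lies in $|y|\leq2\eta^3$, and the opaque points within $2\eta$ of either copy of $\gamma_0$ have $|y|\geq d-\mu_0/10$. The first cone point passed by $\gamma_1$ is opaque and has $|y|\leq d-9\mu_0/10$. By symmetry we may suppose that it lies above the axis.

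\emph{Moving the axis onto a cone point.} Let $(x_j',y_j')$ be the developed positions of the opaque points above the axis that $\gamma_1$ passes within $2\eta$. The $x_j'$ lie in $(3\eta,t_1-3\eta)$ and are at least $r_0$ apart, so their number is mild. For slopes $|s|\leq\mu_1/\big(10(t_1+t+3)\big)$, consider the line
$$\ell_s:\quad y=sx+\min_j\,(y_j'-sx_j').$$
Over the range of $\Gamma$, its height is between $\mu_1/2$ and $d-\mu_0/2$.

The minimum is a concave, piecewise linear function of $s$. So on some interval of mild length it is attained by a single index $j$, belonging to an opaque point $v$. For $s$ in the middle third of this interval, the other $(x_l',y_l')$ lie above $\ell_s$ by a mild amount, since $|x_l'-x_j'|\geq r_0$. Thus $\ell_s$ goes through $(x_j',y_j')$. It passes all other opaque points within $2\eta$ of $\Gamma$ at a mild distance, and on the same side as $\Gamma$ does.

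Remove from $\Gamma$ the part of $\gamma_1$ where $|x-x_j'|<3\eta$. The two remaining pieces show that both rays of $\ell_s$ from $v$ are dark. The angle between these rays, measured on the side of $\gamma_1$, is $\pi$. As $s$ varies they sweep out intervals $\Theta$ and $\Theta+\pi$ of mild length.
\end{proof}

From now on there are no opaque points, so Lemma~\ref{lem:local} holds along every path.

\section{Wave packets and closed paths}

A \emph{scale} is a power $\Lambda=k^\epsilon$ with $\epsilon\in(0,1/200]$ fixed. A quantity is \emph{$\Lambda$-small} if it is $O(e^{-m\Lambda^2})$ for some mild $m$. This property survives multiplication by $k^Ce^{C\Lambda}$. On the plane we define
$$\Pi_\Lambda f(z)=\frac{\Lambda^2}{2\pi}\int_{|z'|<\eta^2}f(z+z')\,e^{-ikx'-\Lambda^2|z'|^2/2}\,dz'.$$
This operator selects the waves whose direction is within about $\Lambda/k$ of $e_1$. The $\Pi_\Lambda$ are contractions on $L^\infty$, and they commute with translations and with one another. If $\|f\|_{L^2}\leq k^Ce^{C\Lambda}$, replacing the cutoff by another one of mild radius changes $\Pi_\Lambda f$ by a $\Lambda$-small amount.

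We say that $u$ is \emph{$\Lambda$-small at the frame $p$} if $\Pi_\Lambda u_p$ is $\Lambda$-small on $|z|\leq\eta/10$.

\begin{lemma}\label{lem:packet}
Let $t=k/\Lambda^2$. If a path from $p$ to $B$ develops in the rectangle $|x|\leq t$, $|y|\leq\eta/10$, then $u$ is $\Lambda$-small at $p$.
\end{lemma}

\begin{proof}
For $|z_0|\leq\eta/10$, let
$$G_s(z)=\frac{e^{-ikx}}{2\pi V_s}\exp\Big(-\frac{|z-z_0-se_1|^2}{2V_s}\Big),\qquad V_s=\frac1{\Lambda^2}+\frac{s}{ik}.$$
Then $\pa_sG_s=-(2ik)^{-1}(\Delta-k^2)G_s$, and $\Re V_s^{-1}\geq\Lambda^2/2$ for $|s|\leq t$. The center of $G_{x(\tau)}$ is within $\eta/5$ of $z(\tau)$, so cutting it off at distance $\eta/2$ from $z(\tau)$ produces only $\Lambda$-small errors. By Lemma~\ref{lem:local}, applied on short pieces of the path, $\int u_\tau G_{x(\tau)}$ is constant up to a $\Lambda$-small error. At the end it is negligible. At the start its modulus is $|\Pi_\Lambda u_p(z_0)|$, again up to a $\Lambda$-small error.
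\end{proof}

Together with Proposition~\ref{prop:connect}, this forces a short closed path through every frame at which $u$ is not small.

\begin{lemma}\label{lem:close}
Suppose that $p$ is at distance at least $\eta^2$ from $\Sigma$, and that no path as in Lemma~\ref{lem:packet} starts at $p$. Then there is a closed path at $p$ made of a geodesic of length $L\in[\eta^3,k^{1/5}]$ and two segments of length at most $k^{-1/10}$. It develops within $O(k^{-1/10})$ of the $x$-axis. Its holonomy is the time one map of a Killing field
$$K=(a_1-\alpha y)\pa_x+(a_2+\alpha x)\pa_y,$$
where $a_1\sim L$ and
\begin{equation}\label{closing}
h:=|a_2|+a_1/k\leq Ck^{-1/10},\qquad k|\alpha|\leq\Lambda^5h.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=\eta/100t$. Call a frame \emph{accessible} if it makes an angle less than $\delta$ with the transport of $p$ along a path that develops in $|x|<t/2$, $|y|<\eta/20$. No accessible frame is joined to $B$ by a path with $\int|dx|\leq t/4$ and $\int|dy|\leq\eta/100$, since the concatenated path would be as in Lemma~\ref{lem:packet}. By Proposition~\ref{prop:connect}, an open set of accessible frames therefore has measure at most $m\delta$, with $m$ mild.

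The geodesics from $\mathcal C(p,k^{-1/10},\delta)$ remain accessible until time $k^{1/5}$. By Lemma~\ref{lem:return}(1), one of them returns at a time $L\leq k^{1/5}$. We have $L\geq\eta^3$ because the ball of that radius about $p$ is Euclidean. Join both ends of this geodesic to $p$ along the section. The resulting closed path has rotation angle $|\alpha|<2\delta$, and it satisfies all the assertions except perhaps the last.

To bound $\alpha$, go around the path $j$ times. The developed endpoint has $|x|\leq2ja_1$ and $|y|\leq jh+j^2|\alpha|a_1$. Hence the development stays well inside the smaller rectangle for
$$j\leq n:=C^{-1}\min\Big(\frac t{a_1},\ \frac\eta h,\ \Big(\frac{\eta}{|\alpha|a_1}\Big)^{1/2}\Big).$$
Note that $n\to\infty$ and $n\alpha\to0$. After $j$ turns the transport of $p$ is $p$ rotated by $-j\alpha$. Since $|\alpha|<2\delta$, an interval of directions of length $n|\alpha|$ is accessible at every point within $\eta^3$ of $p$. Thus $\eta^6n|\alpha|\leq m\delta$. Considering each term of the minimum, we get
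$$|\alpha|\leq m'\big(\delta a_1/t+\delta h+\delta^2a_1\big)\leq3m'\Lambda^4h/k$$
with $m'$ mild.
\end{proof}

\section{Monodromy along a closed path}

Let $M$ be a scale. We call a function on the plane \emph{$M$-slow} if, for each fixed $R$, it differs on $|z|\leq R$ by an $M$-small error from $e^{ikx}H$, where $H$ is holomorphic and bounded by $e^{C_RM}$ on the ball of radius $R$ in $\CC^2$. The function need only be defined on discs whose radii tend to infinity. This class is preserved by sums, by bounded translations and by every $\Pi_\Lambda$.

\begin{lemma}\label{lem:slow}
If an $M$-slow function is $M$-small on a disc of mild radius with bounded center, then it is $M$-small on every bounded set.
\end{lemma}

\begin{proof}
Restrict $H$ to the complexification of a real line through the center of the disc, and apply the two-constants theorem in a large disc slit along a diameter of the small one. The slit has mild harmonic measure $m'$. We obtain the bound $e^{CM-m'mM^2}$, which is $M$-small.
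\end{proof}

\begin{prop}\label{prop:mode}
Under the hypotheses of Lemma~\ref{lem:close}, either $u$ is $\Lambda$-small at $p$, or there are a function $W$ on the plane and a number $b\geq1$ such that for every scale $M\geq\Lambda^{12}$:
\begin{enumerate}
\item $\Pi_M(u_p-W)$ is $M$-small on $|z|\leq\eta/10$;
\item if $b\notin(M,M^3)$, then $\Pi_MW$ is $M$-slow.
\end{enumerate}
\end{prop}

By Lemma~\ref{lem:packet}, this alternative holds at every frame at distance at least $\eta^2$ from $\Sigma$.

\begin{proof}
\emph{A periodic solution.} Write $(a_1,a_2)=\ell(\cos\vartheta,\sin\vartheta)$ and $\kappa=\alpha/\ell$. The orbit of the origin under $K$ is a line or circle of curvature $\kappa$. Let $\sigma$ be arc length along it and let $\rho$ be the signed distance from it. Then $K=\ell\pa_\sigma$, and the metric is $(1-\kappa\rho)^2d\sigma^2+d\rho^2$.

Develop the closed path periodically, and glue the functions $u_\tau$ by a periodic partition of unity in $\sigma$. This gives a function $\tilde u$ on the annulus $\{\sigma\in\RR/\ell\ZZ,\ |\rho|<\eta/2\}$, with $\|\tilde u\|_{L^2}\leq k^C$. By Lemma~\ref{lem:local}, $\tilde u-u_p$ is negligible for $|z|\leq\eta/3$, and $(\Delta-k^2)\tilde u$ is negligible as a distribution of order one. The eigenvalues of $K$ on the annulus lie in $2\pi i\ZZ$.

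\emph{Only one mode contributes.} Let $M\geq\Lambda$ be a scale and put $\mu=\Lambda^5M^7h$. Let $P$ be the projection onto any set of eigenvalues of $K$ at distance at least $\mu$ from $ika_1$. We claim that
\begin{equation}\label{killed}
\Pi_MP\tilde u\ \text{ is $M$-small on } |z|\leq\eta/10.
\end{equation}
Put $\mathcal D=K-ika_1+(a_1/2ik)(\Delta-k^2)$. Then
$$e^{-ikx}\,\mathcal D\,e^{ikx}=-ik\alpha y-\alpha y\,\pa_x+(a_2+\alpha x)\pa_y+\frac{a_1}{2ik}\Delta.$$
By \eqref{closing}, the coefficients of this operator are affine and $O(\Lambda^5h)$.

Let $n=\lceil M^2\rceil$. In the kernel of $\Pi_M$, use a smooth cutoff whose derivatives of order $j\leq2n+3$ are bounded by $(Cn/\eta^2)^j$. The kernel becomes a test function $\psi$ such that the derivatives of $e^{ikx}\psi$ of these orders are bounded by $k^C(CnM)^j$. Hence the transpose of $\mathcal D$ satisfies
$$\|(\mathcal D^{\mathsf t})^n\psi\|_{L^2}\leq k^C(C\Lambda^5hM^6)^n.$$
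Let $v_j=(K-ika_1)^{-j}P\tilde u$. This Fourier multiplier in $\sigma$ commutes with $\Delta$, and has norm at most $\mu^{-j}$ on $L^2$ and on $H^{-3}$. So $\mathcal Dv_j-v_{j-1}$ is negligible in $H^{-3}$ for $j\leq n$. Factors $k^{Cn}$ are harmless here, since $n\leq2k^{1/100}$. Integrating by parts $n$ times, we obtain
$$\Big|\int\psi\,P\tilde u\Big|\leq k^C(C/M)^n+\text{negligible},$$
which proves \eqref{killed}.

Let $i\ell\xi$ be the eigenvalue nearest to $ika_1$. Since $\mu\to0$, \eqref{killed} disposes of all the other modes. If $|\ell\xi-ka_1|\geq\Lambda^{12}h$, then \eqref{killed} with $M=\Lambda$ and $P=\mathrm{Id}$ shows that $u$ is $\Lambda$-small at $p$. Otherwise put
$$\omega=k\sin\vartheta,\qquad b=kh/\ell=|\omega|+\cos\vartheta\leq k^{9/10+o(1)}.$$
We then have
\begin{equation}\label{tuned}
|\xi-k\cos\vartheta|\leq\Lambda^{12}b/k=o(1),\qquad k|\kappa|\leq\Lambda^5b/k=o(1).
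\end{equation}

\emph{The remaining mode.} Write it as $e^{i\xi\sigma}(1-\kappa\rho)^{-1/2}\tilde w(\rho)$. Then $\tilde w''+q\tilde w$ is negligible as a distribution of order one, where
$$q(\rho)=k^2-\frac{\xi^2-\kappa^2/4}{(1-\kappa\rho)^2}=\omega^2+O(\Lambda^{12}b).$$
The last estimate holds for bounded complex $\rho$, by \eqref{tuned}. Variation of constants costs at most a factor $\exp(k^{0.95})$, so $\tilde w$ differs negligibly from an exact solution $w$ of $w''+qw=0$. The $L^2$ bound and the equation give $|w(0)|+|w'(0)|\leq k^C$. Define
$$W=e^{i\xi\sigma}(1-\kappa\rho)^{-1/2}w(\rho).$$
Assertion (1) follows.

The coordinates $\sigma,\rho$ are holomorphic on bounded sets of $\CC^2$, where they differ from rotated Cartesian coordinates by $O(\kappa)$. In particular $x=\sigma\cos\vartheta-\rho\sin\vartheta+O(\kappa)$. By \eqref{tuned},
$$e^{-ikx}W=e^{i\omega\rho}\,w(\rho)\,(1+o(1)),$$
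and the last factor is holomorphic. If $b\leq M$, then $|q|\leq CM^2$, and Gronwall's inequality shows that $W$ itself is $M$-slow.

If $b\geq M^3$, then $|\omega|\sim b$ and $\sqrt q=\omega+O(\Lambda^{12})$. We use the Liouville--Green theorem \cite[Ch.~6, Thm.~11.1]{Ol}. It gives solutions $q^{-1/4}\exp(\pm i\int\sqrt q)(1+o(1))$, with the corresponding asymptotics for their derivatives, at all points that are reached from a base point by a path on which the exponential increases in modulus and $\int|q^{-1/4}(q^{-1/4})''|\,|d\rho|=o(1)$. Straight segments from distant points of the imaginary axis are such paths. Therefore
$$e^{-ikx}W=H_-+e^{2i\omega\rho}H_+,$$
with $H_\pm$ holomorphic and $O(e^{CM})$ on bounded sets.

The first term contributes an $M$-slow function. To apply $\Pi_M$ to the second, cut off on the square inscribed in $|z'|<\eta^2$ and shift $y'$ by $i\eta^2\operatorname{sgn}(\omega)/10$. On the shifted contour the integrand is $O(\exp(CM^2-|\omega|\eta^2/10))$, and on the two connecting pieces it is $O(\exp(CM-M^2\eta^4/5))$. Both are $M$-small, which proves (2).
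\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{thm:uc}}

Fix scales $\Lambda_0,\dots,\Lambda_7$ with $\Lambda_{j+1}=\Lambda_j^4$ and $\Lambda_7=k^{1/200}$. The intervals $(\Lambda_j,\Lambda_j^3)$ are disjoint. Put $\Pi=\Pi_{\Lambda_0}\cdots\Pi_{\Lambda_7}$.

Up to a $\Lambda_0$-small error, $\Pi$ multiplies a plane wave of direction $s$ by $\prod_j\exp(-k^2(1-\cos s)/\Lambda_j^2)$. The mean of this multiplier over $s$ is at least $1/k$. Let $x_0$ be as in \eqref{somewhere}. By the mean value property for the Helmholtz equation, the average of $\Pi u_p(0)$ over the frames at $x_0$ equals this mean times $u(x_0)$, up to a $\Lambda_0$-small error. So some frame $p_0$ at $x_0$ satisfies
\begin{equation}\label{bright}
|\Pi u_{p_0}(0)|\geq k^{-C}.
\end{equation}
In particular, $u$ is not $\Lambda_j$-small at $p_0$ for any $j$. Proposition~\ref{prop:mode} at the scale $\Lambda_0$ gives $W_0$ and $b_0$. Along a subsequence, choose $\Lambda\in\{\Lambda_2,\Lambda_3\}$ with $b_0\notin(\Lambda,\Lambda^3)$. Then $\Pi W_0$ is $\Lambda$-slow.

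Join $x_0$ to $B$ by a path of bounded length that stays at distance at least $\eta^2$ from $\Sigma$. Transport $p_0$ along it in steps of length $\eta/100$, obtaining frames $p_i$ with developed positions $z_i$. Stop at the first $N$ for which Proposition~\ref{prop:mode} or Lemma~\ref{lem:packet} shows that $u$ is $\Lambda$-small at $p_N$. This happens in $B$ at the latest, so $N$ is mild. For $1\leq i<N$, Proposition~\ref{prop:mode} at the scale $\Lambda$ gives $W_i$ and $b_i$. We translate $u_{p_i}$ and $W_i$ so that they are centered at $z_i$.

For each $i$ with $0\leq i<N-1$, choose $M\in\{\Lambda_5,\Lambda_6,\Lambda_7\}$ such that neither $b_i$ nor $b_{i+1}$ lies in $(M,M^3)$. Then $\Pi_M(W_i-W_{i+1})$ is $M$-slow. It is $M$-small on $|z-z_i|\leq\eta/20$, because $u_{p_i}-u_{p_{i+1}}$ is negligible. By Lemma~\ref{lem:slow} it is $M$-small on bounded sets. Applying the other factors of $\Pi$ and summing over $i$, we find that
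$$\Pi W_0-\Pi W_{N-1}\ \text{ is $\Lambda$-small on bounded sets.}$$
Lemma~\ref{lem:slow} was applied to each pair separately, so the errors only add.

On $|z-z_N|\leq\eta/20$, the function $\Pi W_{N-1}$ agrees with $\Pi u_{p_N}$ up to a $\Lambda$-small error, and $\Pi u_{p_N}$ is $\Lambda$-small. Hence $\Pi W_0$ is $\Lambda$-small on this disc. By Lemma~\ref{lem:slow} it is $\Lambda$-small at the origin. By Proposition~\ref{prop:mode}(1), so is $\Pi u_{p_0}(0)$. This contradicts \eqref{bright}. \qed

\subsection{Proofs of Theorem~\ref{thm:res} and Corollary~\ref{cor}}\label{sec:other}

Now let $X$ have Euclidean ends. We may assume that $\chi$ is smooth and equal to $1$ on a large compact set. Choose $R_0$ so that each end contains a copy of $\{r\geq R_0\}\subset\RR^2$ on which $\chi$ vanishes. Let $k$ be real and large, and let $u=R(k)f$ with $f$ supported in $\operatorname{supp}\chi$. Write $N$ for the norm of $u$ on the part of $X$ that remains when the sets $r>5R_0$ are removed.

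In each end, $u=\sum a_nH_n^{(1)}(kr)e^{in\varphi}$, and Green's formula gives $\sum|a_n|^2\leq C\|f\|N$. Let $r\geq4R_0$. If $|n|\leq3kR_0$, then $H_n^{(1)}(kr)$ is bounded. If $|n|\geq3kR_0$, then Debye's asymptotics and the monotonicity of $|H_n^{(1)}|$ give
$$|H_n^{(1)}(kr)|\leq e^{-k/C}|H_n^{(1)}(kr')|\quad\text{for } R_0\leq r'\leq2R_0.$$
Let $A$ be the union of the annuli $4R_0\leq r\leq8R_0$. It follows that
$$\|u\|^2_{L^2(A)}\leq C\|f\|N+Ce^{-k/C}N^2.$$

Close up each end by identifying opposite sides of a large square. Cut $u$ off between $r=5R_0$ and $r=6R_0$, and apply Theorem~\ref{thm:uc} on the resulting closed surface, with $U$ outside the support. Interior elliptic estimates for the commutator give
$$N\leq\exp(k^{1-c})\big(\|f\|+Ck\|u\|_{L^2(A)}\big).$$
Combining the last two inequalities, we get $\|\chi R(k)\chi\|\leq\exp(3k^{1-c})$.

Write $R_\chi=\chi R\chi$. The resolvent identity of Vodev \cite[\S5]{Vo} uses only the free resolvent on the ends, and it gives
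$$\|R_\chi(\lambda)-R_\chi(k)\|\leq k^C|\lambda-k|\,\big(1+\|R_\chi(\lambda)\|\big)\big(1+\|R_\chi(k)\|\big)$$
for $|\lambda-k|\leq1$, away from poles. For any $a\in(1-c,1)$ and $|\lambda-k|\leq\exp(-k^a)$, the term $\|R_\chi(\lambda)\|$ on the right can be absorbed. So $R_\chi$ is bounded there by $\exp(k^a)$ and has no poles. This proves Theorem~\ref{thm:res}.

For Corollary~\ref{cor}, apply Theorem~\ref{thm:uc} to the double of $\Omega$. The lower bound on the mass is immediate. If an eigenfunction vanishes to order at least $T=16k^{1-c}$ at a point as in the statement, then \eqref{high} applies to its expansion about that point. It bounds the eigenfunction by $Ck2^{-T}$ on the ball of radius $k^{-c}$, contradicting the lower bound.

Finally, if $(\Delta-k^2+ikb)u=f$, then $k\int b|u|^2\leq\|f\|\|u\|$. Theorem~\ref{thm:uc}, with $U$ inside a fixed ball on which $b$ is bounded below, gives $\|u\|\leq\exp(3k^{1-c})\|f\|$ for large $k$. The generator of the damped wave semigroup has no imaginary spectrum, by unique continuation, and its resolvent at $ik$ is thus $O(\exp(C|k|^{1-c}))$. For a bounded semigroup, such a bound implies decay at the rate $(\log t)^{-1/(1-c)}$ on the domain of the generator \cite[Theorem~1.5]{BD}. \qed

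\appendix

\section{An inequality on the unit tangent bundle}

We prove \eqref{pestov}. In a local Euclidean complex coordinate, with $\theta$ the angle of the frame,
$$\sH_1=e^{i\theta}\pa+e^{-i\theta}\bar\pa,\qquad-i\sH_2=e^{i\theta}\pa-e^{-i\theta}\bar\pa.$$
Write $F=\sum F_je^{ij\theta}$. Each $F_j$ is a Lipschitz section of a flat unitary line bundle over $X_k$, and $F_0$ is a real function. The $j$-th coefficients of $\sH_1F$ and $-i\sH_2F$ are $\pa F_{j-1}\pm\bar\pa F_{j+1}$. The real part of their inner product is $\|\pa F_{j-1}\|^2-\|\bar\pa F_{j+1}\|^2$. Summing over $j\geq1$ gives
$$\|\pa F_0\|^2+\|\pa F_1\|^2+\sum_{j\geq2}\big(\|\pa F_j\|^2-\|\bar\pa F_j\|^2\big)\leq C\|\sH_1F\|\,\|\sH_2F\|.$$
By Stokes' theorem, the $j$-th term of the sum equals $\frac12\Im\int_{\pa X_k}\overline{F_j}\,dF_j$. The boundary has length $O(k^{-5})$, so by Cauchy--Schwarz and Parseval these terms total $O(k^{-5}N)$. Hence
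$$\|\nabla F_0\|^2\leq C\big(\|\sH_1F\|\,\|\sH_2F\|+k^{-5}N\big).$$

By scale invariance, $F_0$ extends over the small balls about the cone points with its Dirichlet integral multiplied by at most a constant. It vanishes on $B$, so the Poincar\'e inequality on $X$ gives $\|F_0\|^2\leq Cr_B^{-2}\|\nabla F_0\|^2$. Since $\int F=2\pi\int F_0$, the inequality \eqref{pestov} follows.

\end{document}
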